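# The 2D Navier–Stokes equations with four-mode noise are strong Feller and mix in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Navier–Stokes equations on the torus, at any positive viscosity, driven by a white-in-time noise that may act on only four Fourier modes. We prove that the transition operators map bounded measurable functions to $C^\infty$ functions. In particular they are strong Feller, contrary to the expectation stated by Hairer and Mattingly. All transition probabilities are equivalent to the invariant measure and converge to it exponentially fast in weighted total variation. The results allow an analytic time-dependent force, for example a quasi-periodic one. The main step is a quantitative Hörmander estimate: the frequencies up to $N$ can be observed from the forced modes at cost $e^{O(N\log N)}$, which is beaten by the viscous damping $e^{-\nu N^2t}$.

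## 1. Introduction

### 1.1 Setting

Equip $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$ with normalised Lebesgue measure. Let $H$ be the space of real mean-zero $L^2$ functions, with norm $\|\cdot\|$, and let $\Lambda=(-\Delta)^{1/2}$. We study the vorticity equation

$$dw=\big(\nu\Delta w-\mathcal Kw\cdot\nabla w+f(t)\big)\,dt+G\,dW. \tag{1}$$

Here $\nu>0$ is arbitrary, $\mathcal K$ is the Biot–Savart operator, $W$ is a cylindrical Wiener process on a separable Hilbert space $U$ (for instance $\mathbb R^4$), and $G:U\to H$ is bounded. We write $P_{s,t}$ for the transition operators and kernels. Our hypotheses are as follows.

**(H1)** The range of $G$ contains $\cos(\ell\cdot x)$ and $\sin(\ell\cdot x)$ for all $\ell$ in a finite symmetric set $\mathcal Z\subset\mathbb Z^2\setminus\{0\}$. This set generates the group $\mathbb Z^2$ and has two elements of different lengths.

**(H2)** For some $\sigma>0$, the operator $e^{\sigma\Lambda}G$ is Hilbert–Schmidt, and $t\mapsto e^{\sigma\Lambda}f(t)$ extends to a bounded holomorphic map from $\{|\operatorname{Im}t|<\sigma\}$ to the complexification $H_{\mathbb C}$.

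Condition (H1) is that of Hairer and Mattingly [HM06]. The model case is $f=0$ and
$$GW=W_1\sin x_1+W_2\cos x_1+W_3\sin(x_1+x_2)+W_4\cos(x_1+x_2).$$
Condition (H2) allows every quasi-periodic force $\Psi(\alpha t,x)$ with $\Psi$ real analytic on $\mathbb T^n\times\mathbb T^2$.

### 1.2 Previous results

For non-degenerate noise whose coefficients are bounded below by a power of the frequency, the strong Feller property goes back to Flandoli and Maslowski [FM]. Exponential mixing in weighted total variation for rough non-degenerate noise is due to Goldys and Maslowski [GM]. Following Eckmann and Hairer [EH], such methods can leave finitely many modes unforced.

For finitely many forced modes, the best known results are these.

- Mattingly and Pardoux [MP] proved that finite-dimensional projections of the solution have smooth densities.
- Hairer and Mattingly introduced the weaker *asymptotic* strong Feller property. They proved unique ergodicity [HM06, HM11] and a spectral gap in a Wasserstein distance [HM08].
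- Liu and Lu [LL], the starting point of this paper, proved Wasserstein mixing and limit theorems for Hölder observables under quasi-periodic forcing.

The strong Feller property itself has remained open, and it has been expected to fail. According to [HM08, §1], the equation "is not expected to have the strong Feller property", and mixing estimates in total variation are not expected either. The question is recorded as open in [BBP, §2.7]. Cooperman and Rowan [CR, §1.2] repeat the negative expectation; see also the discussion in [LLSW, §1.1].

### 1.3 New results

For a map $\Phi$ from $H$ to a normed space, put $[\Phi]_\eta=\sup_we^{-\eta\|w\|^2}\|\Phi(w)\|$. The constant $\eta_0>0$ is fixed in Lemma 2.1.

**Theorem 1 (smoothing).** *Assume (H1) and (H2). Let $0<\eta<\eta'\le\eta_0$, and let $\varphi:H\to\mathbb R$ be Borel with $[\varphi]_\eta<\infty$. Then $P_{s,s+t}\varphi$ is infinitely Fréchet differentiable for every $t>0$. For every $k\ge1$ and $\varepsilon>0$ there is a constant $C$, independent of $\varphi$, such that*
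$$[D^kP_{s,s+t}\varphi]_{\eta'}\le\exp\big(Ct^{-1-\varepsilon}\big)\,[\varphi]_\eta,\qquad s\in\mathbb R,\quad 0<t\le1. \tag{2}$$
*In particular, $P_{s,s+t}$ is strong Feller, and $w\mapsto P_{s,s+t}(w,\cdot)$ is locally Lipschitz in total variation.*

**Theorem 2 (equivalence and mixing).** *Assume (H1) and (H2). There is a unique tight family of probability measures $(\mu_t)_{t\in\mathbb R}$ with $\mu_sP_{s,t}=\mu_t$ for all $s\le t$. It has the following properties.*

*(a) For all $s<t$ and $w\in H$, the measures $P_{s,t}(w,\cdot)$ and $\mu_t$ are mutually absolutely continuous.*

*(b) For $0<\eta\le\eta_0$ there are $C,c>0$ such that, for all $s\le t$ and all Borel $\varphi$ with $[\varphi]_\eta<\infty$,*
$$[P_{s,t}\varphi-\mu_t(\varphi)]_\eta\le Ce^{-c(t-s)}[\varphi]_\eta .$$

If $f$ is independent of time, $\mu_t$ is the unique invariant measure. For quasi-periodic $f$ and finite-dimensional noise, $(\mu_t)$ is the quasi-periodic invariant measure of [LL].

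**Theorem 3 (sharpness).** *Let $f=0$. Suppose that the range of $G$ is exactly the span of $\cos(\ell\cdot x),\sin(\ell\cdot x)$, $\ell\in\mathcal Z$, for a nonempty finite symmetric set $\mathcal Z\subset\mathbb Z^2\setminus\{0\}$.*

*(a) If (H1) fails, then $P_{0,t}$ is not strong Feller for any $t$.*

*(b) There is $c>0$ such that, for every small $t$, some Borel set $A$ has the property that $P_{0,t}\mathbf 1_A$ has Lipschitz constant at least $e^{c/t}$ on the unit ball.*

So in the setting of [HM06], condition (H1) characterises the strong Feller property, and the exponent $1$ in (2) cannot be lowered.

The proof uses analyticity essentially. We make no claim for the less regular forces or the more general noise profiles allowed in the Wasserstein theorem of [LL].

### 1.4 Method

Viscosity damps frequency $N$ at rate $N^2$, whereas the noise reaches that frequency through only $O(N)$ Lie brackets. Suppose the modes up to $N$ can be steered at cost $e^{O(N\log N)}$. Then a perturbation can be removed by infinitely many steps of summable duration and cost. This is the mechanism of Lebeau and Robbiano [LR] for the heat equation.

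The known bounds on the Malliavin matrix [MP, HM11] lose a fixed power at each bracket and do not give such a cost. In Section 3 we treat all the brackets at once, as a single coefficient of a Gaussian polynomial. We then make the bound uniform over all directions by repeated trials and a net argument, as is done for tall random matrices [LPRT]. This uniformity lets us apply the bound to the non-adapted adjoint solution in Section 4.

Section 5 turns the resulting observability inequality into derivative bounds, using the regularised integration by parts of [HM06]. The link between weak observability and the asymptotic strong Feller property is studied in [LX].

## 2. Preliminaries

Constants may depend on $\nu$, $G$, $\mathcal Z$, the bounds in (H2), and fixed parameters such as $k,\eta,\eta',\gamma$. They never depend on the initial time, which we usually take to be $0$.

Write $Z=GW$, $e_k=e^{ik\cdot x}$, $u=\sum\hat u(k)e_k$ and $\|u\|_r=\|\Lambda^ru\|$. Let $\Pi_N$ be the projection onto frequencies $|k|\le N$, and put $\Pi_N^\perp=I-\Pi_N$ and $H_N=\Pi_NH$. Define the symmetric bilinear map $B$ by $2B(u,v)=-\mathcal Ku\cdot\nabla v-\mathcal Kv\cdot\nabla u$. We extend $B$ and $\langle\cdot,\cdot\rangle$ complex-bilinearly to $H_{\mathbb C}$, and write $\top$ for the transpose. With $j\wedge k=j_1k_2-j_2k_1$,

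$$2B(e_j,e_k)=c(j,k)\,e_{j+k},\qquad c(j,k)=(j\wedge k)\big(|k|^{-2}-|j|^{-2}\big). \tag{3}$$

Equation (1) is globally well posed, and its solution depends smoothly on the initial condition and the noise path; see [KS]. Let $J^{(j)}_{s,t}$ be the $j$-th derivative, at the point $w_s$, of the flow from time $s$ to time $t$, and let $J_{s,t}=J^{(1)}_{s,t}$. Let $\mathcal D^u_r$ be the Malliavin derivative at time $r$ in the direction $u\in U$. Then $\mathcal D_r^uw_t=J_{r,t}Gu$ for $r\le t$.

**Lemma 2.1.** *There is $\eta_0>0$ such that*
$$\mathbb Ee^{\eta\|w_t\|^2}\le C\exp\big(\eta e^{-\nu t}\|w_0\|^2\big),\qquad 0<\eta\le2\eta_0,\quad t\ge0. \tag{4}$$
*For each $k$ there is a random variable $\Gamma\ge1$ such that, for all times in $[0,1]$, all $1\le j\le k$, and all $p,\delta>0$,*
$$\|J^{(j)}_{s,t}\|\le\Gamma,\qquad\|\mathcal D^u_rJ_{s,t}\|\le\Gamma\|Gu\|,\qquad\mathbb E\Gamma^p\le C_{p,\delta}\,e^{\delta\|w_0\|^2}. \tag{5}$$

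*Proof.* These bounds are standard. Itô's formula for $\|w\|^2$ and the exponential martingale inequality give (4). They also give $\mathbb E\exp(\eta\nu\int_0^1\|w\|_1^2)\le Ce^{\eta\|w_0\|^2}$ for small $\eta$. See [HM06] and [LL, Lemma 5.1]; only $\nu$, $\sup_t\|f(t)\|$ and $\|G\|_{HS}$ enter.

Each derivative of the flow solves $\dot\zeta=\nu\Delta\zeta+2B(w,\zeta)+h$, where $h$ is a sum of terms $B(\zeta',\zeta'')$ formed from lower derivatives. We have
$$|\langle B(w,\zeta),\zeta\rangle|\le C\|w\|_1\|\zeta\|^{3/2}\|\zeta\|_1^{1/2},\qquad\|B(\zeta',\zeta'')\|_{-1}\le C\big(\|\zeta'\|_1\|\zeta''\|+\|\zeta'\|\|\zeta''\|_1\big).$$
By induction, energy estimates bound these derivatives in $L^\infty_tL^2_x\cap L^2_tH^1_x$ by $\Gamma=C\exp(C\int_0^1\|w\|_1^{4/3})$. After increasing $C$, this also covers
$$\mathcal D^u_rJ_{s,t}\xi=J^{(2)}_{r\vee s,t}[J_{r,r\vee s}Gu,\,J_{s,r\vee s}\xi].$$
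The moment bound follows because $4/3<2$. ∎

**Lemma 2.2.** *Let $m:\mathbb Z^2\to\mathbb R$ be $b$-Lipschitz, and let $e^m$ be the Fourier multiplier with symbol $e^{m(k)}$. Then, with an absolute constant,*
$$\|e^mB(u,v)\|_{-5/4}\le C\|e^{b\Lambda}u\|\,\|e^mv\|.$$

*Proof.* We have $|c(j,k)|\le|j+k|(|j|^{-1}+|k|^{-1})$ and $m(j+k)\le b|j|+m(k)$. By duality, it suffices to bound $\sum_{j,l}|j|^{-1}\alpha_j\,\beta_{l-j}\,|l|^{-1/4}\gamma_l$ for nonnegative unit vectors $\alpha,\beta,\gamma\in\ell^2$. Hölder's inequality bounds $(|j|^{-1}\alpha_j)$ in $\ell^{16/15}$ and $(|l|^{-1/4}\gamma_l)$ in $\ell^{16/9}$. Young's convolution inequality applies because $\frac{15}{16}+\frac12+\frac9{16}=2$. ∎

Define the event
$$\Omega_\tau=\Big\{\sup_{t\le\tau}\|e^{\sigma\Lambda}Z(t)\|\le\tfrac12\Big\}.$$
Brownian scaling and Fernique's theorem give $\mathbb P(\Omega_\tau^c)\le Ce^{-c/\tau}$. The next lemma is a form of the analytic smoothing of Foias and Temam [FT].

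**Lemma 2.3.** *There is $C_0\ge1$ such that, for small $\tau$ and $\|w_0\|\le\tau^{-1/3}$, the following hold on $\Omega_\tau$:*
$$\|e^{\sqrt t\Lambda}w_t\|\le C_0\tau^{-1/3},\qquad\|e^{\sqrt t\Lambda}J_{0,t}\|\le C_0\qquad(0\le t\le\tau), \tag{6}$$
$$\|e^{\sqrt\tau\Lambda/2}J^*_{s,\tau}\|\le C_0\qquad(\tau/2\le s\le3\tau/4). \tag{7}$$

*Proof.* We use $\sqrt t\le\sqrt r+\sqrt{t-r}$ and the multiplier bounds
$$\|e^{\sqrt t\Lambda}e^{\nu t\Delta}\|\le C,\qquad\|\Lambda^{5/4}e^{\sqrt t\Lambda}e^{\nu t\Delta}\|\le Ct^{-5/8}.$$
The mild form of (1) is
$$w_t=e^{\nu t\Delta}w_0+Z(t)+\int_0^te^{\nu(t-r)\Delta}\big(f+\nu\Delta Z\big)(r)\,dr+\int_0^te^{\nu(t-r)\Delta}B(w_r,w_r)\,dr.$$
Work in the norm $\sup_{t\le\tau}\|e^{\sqrt t\Lambda}w_t\|$, with $\sqrt\tau\le\sigma/2$. The first three terms are $O(\tau^{-1/3})$. By Lemma 2.2, the last term is a bilinear map of norm $O(\tau^{3/8})$. Since $3/8>1/3$, Picard iteration converges. Its limit is $w$, because Lemma 2.2 with $m=0$ gives uniqueness of bounded mild solutions. This proves the first bound.

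Now let $0\le b\le\sqrt s$. The function $\xi_t=J_{s,t}\xi$ solves
$$\xi_t=e^{\nu(t-s)\Delta}\xi+2\int_s^te^{\nu(t-r)\Delta}B(w_r,\xi_r)\,dr.$$
The symbol $(\sqrt{r-s}-b)|k|$ is $\sqrt r$-Lipschitz. So, in the norm $\sup_t\|e^{(\sqrt{t-s}-b)\Lambda}\xi_t\|$, the integral operator has norm $O(\tau^{3/8-1/3})$. It follows that
$$\|e^{(\sqrt{t-s}-b)\Lambda}J_{s,t}\xi\|\le C_0\|e^{-b\Lambda}\xi\|.$$
Taking $s=b=0$ completes (6). Taking $t=\tau$ and $b=\sqrt\tau/2\le\sqrt{\tau-s}$ gives (7) by duality. ∎

## 3. A quantitative Hörmander estimate

By (H1), we can choose unit vectors $u_i\in U$ so that the functions $g_i=Gu_i$ are nonzero multiples of the functions $\cos(\ell\cdot x)$ and $\sin(\ell\cdot x)$, $\ell\in\mathcal Z$, one for each. Put $T_i=2B(g_i,\cdot)$. Note that
$$B(g_i,g_i)=0,\qquad|\langle p,g_i\rangle|\le|G^*p|_U.$$

### 3.1 Frequency $N$ is reached in $O(N)$ brackets

Call a step $k\to k+\ell$ *admissible* if $\ell\in\mathcal Z$ and $c(\ell,k)\ne0$. The latter means that $\ell\wedge k\ne0$ and $|\ell|\ne|k|$.

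**Lemma 3.1.** *Every $k\in\mathbb Z^2\setminus\{0\}$ can be reached from $\mathcal Z$ by $n$ admissible steps, for some $1\le n\le C|k|$. Consequently, for every $p\in H$ and $N\ge1$ there are $1\le n\le CN$ and indices $i_0,\dots,i_n$ such that*
$$|\langle p,T_{i_1}\cdots T_{i_n}g_{i_0}\rangle|\ge C^{-N}\|\Pi_Np\|. \tag{8}$$

*Proof.* Let $R=\max_{\ell\in\mathcal Z}|\ell|$.

*Moving far from the origin.* Let $|k|>3R$ and $\ell\in\mathcal Z$. If $k\wedge\ell\ne0$, the step $k\to k+\ell$ is admissible. Otherwise choose $b\in\mathcal Z$ not parallel to $\ell$. Then the steps $k\to k+b\to k+b+\ell\to k+\ell$ are admissible. Each unit coordinate vector and its negative are sums of elements of $\mathcal Z$. Hence, outside a fixed square $\Sigma$ centred at $0$, each lattice point is joined to its nearest neighbours by a bounded number of admissible steps. Any two points $k',k''\notin\Sigma$ are therefore joined by $O(|k'|+|k''|)$ such steps.

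*Leaving $\Sigma$.* The set $\mathcal Z$ is not collinear and has elements of different lengths. So it contains non-parallel $a,b$ with $|a|>|b|$. By symmetry we may assume $a\cdot b\ge0$. All steps of $a\to a+b\to a+2b\to\cdots$ are then admissible.

*Arriving at $k$.* Choose $\ell\in\mathcal Z$ not parallel to $k$, with $k\cdot\ell\ge0$. Then $|k+j\ell|>j|\ell|$ for $j\ge1$. So the steps $k+j\ell\to k+(j-1)\ell\to\cdots\to k$ are admissible, and $k+j\ell\notin\Sigma$ for some $j\ge1$ independent of $k$.

Concatenating these paths proves the first claim.

Admissible steps satisfy $|c(\ell,k)|\ge1/(2R^4)$. Each $e_\ell$, $\ell\in\mathcal Z$, is a complex combination of two of the $g_i$. By (3), $e_k$ is therefore a combination of words $T_{i_1}\cdots T_{i_n}g_{i_0}$ whose coefficients have moduli summing to at most $C^n$. To obtain (8), choose $|k|\le N$ with $|\hat p(k)|\ge\|\Pi_Np\|/(3N)$. ∎

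### 3.2 One direction on one short interval

Let $L$ be a large integer and $B_L=\Pi_LB$. By Lemma 2.2, $\|B_L(u,v)\|\le L^2\|u\|\|v\|$ on $H_{\mathbb C}$. On $H_L$ define
$$F(t,X)=\nu\Delta X+B_L(X,X)+\Pi_Lf(t),\qquad A(X)=\nu\Delta+2B_L(X,\cdot).$$
For complex $X$ with $\|X\|\le4L$, and for $|\operatorname{Im}t|<\sigma$,
$$\|F(t,X)\|\le CL^4,\qquad\|A(X)\|\le CL^3. \tag{9}$$
Consider the Galerkin system and its adjoint linearisation, both solved *forward* in time:
$$dX=F(t,X)\,dt+\Pi_L\,dZ,\qquad\dot p=-A(X)^\top p. \tag{10}$$
Since $\langle B_L(X,X),X\rangle=0$, this defines a global Markov process $(X_t,p_t)$ on $H_L\times H_L$.

**Lemma 3.2.** *There is $K\ge1$ such that the following holds for all large $L$ and all integers $1\le N\le\sqrt L$. If the initial data are deterministic and satisfy*
$$\|X_0\|\le2L,\qquad\|p_0\|\le2,\qquad\|\Pi_Np_0\|\ge1/L, \tag{11}$$
*then*
$$\mathbb P\Big(\max_{0\le t\le L^{-12}}|G^*p_t|\ge L^{-KN}\Big)\ge\frac1L.$$

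*Proof.* Choose $n$ and $i_0,\dots,i_n$ by Lemma 3.1 for $p=p_0$. For large $L$ we have $(n+1)R\le L$. Hence the word in (8) is unchanged if each $T_i$ is replaced by $\Pi_LT_i$, and we make this replacement.

**Step 1: scaling.** Let $\omega=\Pi_LZ|_{[0,1]}$. For a complex parameter $\rho$, consider on $0\le s\le1$ the system
$$v'=\rho^2F(\rho^2s,v+\rho\omega),\qquad q'=-\rho^2A(v+\rho\omega)^\top q,\qquad(v,q)(0)=(X_0,p_0). \tag{12}$$
Put $y(\rho)=\langle q(1),g_{i_0}\rangle$. By Brownian scaling, for each real $\rho>0$,
$$y(\rho)\ \text{ has the law of }\ \langle p_{\rho^2},g_{i_0}\rangle. \tag{13}$$

For every continuous path $\omega$, the function $y$ is holomorphic near $0$, by (H2). Write $y(\rho)=\sum_jy_j\rho^j$. Suppose that $\sup_s\|\omega(s)\|\le L$ and $|\rho|\le L^{-3}$. Then (9) shows that (12) has a solution on $[0,1]$ with $\|v\|\le3L$ and $\|q\|\le3$, and this solution is holomorphic in $\rho$. Cauchy's estimate gives
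$$|y_j|\le CL^{3j}\quad\text{for all }j,\qquad\text{on the event }\{\sup_s\|\omega(s)\|\le L\}. \tag{14}$$
This event has probability at least $3/4$ for large $L$.

**Step 2: the coefficient $y_{3n}$ contains the bracket.** For $1\le j\le n$, let $h_j$ be the tent function supported on $[\frac{j-1}n,\frac jn]$ with slopes $\pm\sqrt n$. Then $\int(h_j')^2=1$ and $\int h_j=\lambda:=\frac14n^{-3/2}$.

The variables $z_j=\int_0^1h_j'\,d\langle W,u_{i_j}\rangle$ are independent standard Gaussians, and $\mathbb E[z_j\omega(s)]=h_j(s)g_{i_j}$. Therefore
$$\omega=\omega^\perp+\sum_{j=1}^nz_jh_jg_{i_j},$$
where $\omega^\perp$ is independent of $z=(z_1,\dots,z_n)$. We condition on $\omega^\perp$.

Put
$$\zeta=\rho^3z,\qquad\chi(s)=\sum_j\zeta_jh_j(s)g_{i_j},\qquad\tilde v=v+\rho\omega^\perp,$$
so that $v+\rho\omega=\tilde v+\rho^{-2}\chi$. At each time, $\chi$ is a multiple of a single $g_i$. Thus $B(\chi,\chi)=0$, and (12) becomes
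$$v'=\rho^2F(\rho^2s,\tilde v)+A(\tilde v)\chi,\qquad q'=-\big(\rho^2A(\tilde v)+2B_L(\chi,\cdot)\big)^\top q.$$

Now regard $(\rho,\zeta)\in\mathbb C^{1+n}$ as independent parameters. The right-hand sides are holomorphic in them and vanish at $(\rho,\zeta)=0$. So $\langle q(1),g_{i_0}\rangle$ is a holomorphic function $\Psi(\rho,\zeta)$ near the origin, real for real arguments. For each $z$ and small $\rho$ we have $y(\rho)=\Psi(\rho,\rho^3z)$.

At $\rho=0$ the equation for $q$ can be solved explicitly:
$$\Psi(0,\zeta)=\big\langle p_0,\,e^{-\lambda\zeta_1T_{i_1}}\cdots e^{-\lambda\zeta_nT_{i_n}}g_{i_0}\big\rangle.$$
Writing $\Psi=\sum\Psi_{a,\alpha}\rho^a\zeta^\alpha$, we find
$$y_{3n}=Q(z):=\sum_{a+3|\alpha|=3n}\Psi_{a,\alpha}z^\alpha .$$
Thus $Q$ is a real polynomial of degree at most $n$. Its coefficient of $z_1\cdots z_n$ comes from $a=0$ and equals
$$(-\lambda)^n\langle p_0,T_{i_1}\cdots T_{i_n}g_{i_0}\rangle .$$
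Every other monomial of degree at most $n$ omits some variable. So this coefficient equals $\mathbb E_z[Q(z)z_1\cdots z_n]$. By Cauchy–Schwarz, (8) and (11),
$$\|Q\|_{L^2}\ge\lambda^nC^{-N}L^{-1}.$$

We use the Carbery–Wright inequality [CW, Theorem 8]. It states that a nonzero real polynomial $Q$ of degree at most $n$ in independent standard Gaussians satisfies
$$\mathbb P\big(|Q|\le\delta\|Q\|_{L^2}\big)\le C_*n\,\delta^{1/n},\qquad\delta>0,$$
with an absolute constant $C_*$. Take $\delta=(4C_*n)^{-n}$, and recall that $n\le CN\le L$. We obtain a fixed integer $K_1$, with $K_1N\ge3n$, such that
$$\mathbb P\big(L^{-18n}|y_{3n}|\ge L^{-K_1N}\big)\ge3/4. \tag{15}$$

**Step 3: from a coefficient to a value.** For a polynomial $P$ of degree less than $m$, Lagrange interpolation at the points $j/m$, $1\le j\le m$, gives
$$\max_{|\theta|\le1}|P(\theta)|\le\sum_{j=1}^m\frac{(2m)^{m-1}|P(j/m)|}{(j-1)!\,(m-j)!}\le(4e)^m\max_j|P(j/m)|.$$
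Here $\theta$ is complex, so the same bound holds for each coefficient of $P$.

Take $m=(K_1+1)N$ and $P(\theta)=\sum_{j<m}y_jL^{-6j}\theta^j$. The events in (14) and (15) both occur with probability at least $1/2$. When they do, $|y(L^{-6}\theta)-P(\theta)|\le CL^{-3m}$ for $|\theta|\le1$. Looking at the coefficient of $\theta^{3n}$, we get
$$L^{-K_1N}\le(4e)^m\Big(\max_{1\le j\le m}|y(L^{-6}j/m)|+CL^{-3m}\Big).$$
For large $L$ this implies $\max_j|y(L^{-6}j/m)|\ge L^{-2m}$.

Hence there is a deterministic $j$ such that
$$\mathbb P\big(|y(L^{-6}j/m)|\ge L^{-2m}\big)\ge\frac1{2m}\ge\frac1L.$$
By (13), the lemma holds with $K=2(K_1+1)$. ∎

### 3.3 All directions simultaneously

Put $S=\{p\in H_L:\|p\|\le1,\ \|\Pi_Np\|\ge2/L\}$.

**Proposition 3.3.** *There is $K'$ such that the following holds for all large $L$, all integers $1\le N\le\sqrt L$, and all deterministic $X_0$ with $\|X_0\|\le L$. On the event $\{\sup_{t\le L^{-6}}\|Z(t)\|\le1\}$, outside a set of probability at most $e^{-L}$,*
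$$\|G^*p\|_{L^2(0,L^{-6})}\ge L^{-K'N}\qquad\text{for every initial value }p_0\in S.$$

*Proof.* On the stated event, (9) gives, for $t\le L^{-6}$ and every $p_0\in H_L$,
$$\|X_t\|\le2L,\qquad\|\dot p_t\|\le CL^3\|p_0\|,\qquad\|p_t-p_0\|\le CL^{-3}\|p_0\|. \tag{16}$$
In particular, if $p_0\in S$, then $(X_t,p_t)$ satisfies (11) throughout this interval.

Let $\epsilon=L^{-KN}$ and fix $p_0\in S$. Divide $[0,L^{-6}]$ into $L^6$ intervals of length $L^{-12}$. Let $E_j$ be the event that (11) holds at the start of the $j$-th interval and that $|G^*p_t|<\epsilon$ throughout it. Lemma 3.2 is uniform in the initial time, so the Markov property gives
$$\mathbb P\Big(\bigcap_jE_j\Big)\le(1-1/L)^{L^6}\le e^{-L^5}.$$

Since $\dim H_L\le9L^2$, the set $S$ contains an $\epsilon^2$-net with at most $(3\epsilon^{-2})^{9L^2}\le e^{L^3}$ points. Discard the event $\bigcap_jE_j$ for each point of the net. The total probability discarded is at most $e^{L^3-L^5}\le e^{-L}$.

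On what remains, $\max_t|G^*p_t|\ge\epsilon$ for every point of the net. By linearity and (16), $\max_t|G^*p_t|\ge\epsilon/2$ for every $p_0\in S$. The bound on $\dot p$ then gives $|G^*p_t|\ge\epsilon/4$ on an interval of length $\epsilon L^{-7}$. Therefore $\|G^*p\|^2_{L^2}\ge\epsilon^3L^{-7}/16$. ∎

## 4. Observability for the full equation

Define $\mathcal A:L^2(0,\tau;U)\to H$ and its adjoint by
$$\mathcal Av=\int_0^\tau J_{r,\tau}Gv(r)\,dr,\qquad(\mathcal A^*\psi)(r)=G^*J_{r,\tau}^*\psi .$$
The Malliavin matrix of $w_\tau$ is $\mathcal A\mathcal A^*$.

**Proposition 4.1.** *Fix $\gamma\in(\frac12,\frac23)$. For all small $\tau$ and all $\|w_0\|\le\tau^{-1/3}$, there is an event $\Omega'\subset\Omega_\tau$ with $\mathbb P(\Omega')\ge1-Ce^{-c/\tau}$ on which*
$$\|J_{0,\tau}^*\psi\|\le\tau\|\psi\|+e^{\tau^{-\gamma}}\|\mathcal A^*\psi\|\qquad\text{for all }\psi\in H. \tag{17}$$

*Proof.* Set
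$$L=\lceil\tau^{-2}\rceil,\qquad N=\lceil\tau^{-1/2}(\log\tau)^2\rceil,\qquad t_0=\tau/2,\qquad I=[t_0,t_0+L^{-6}].$$
For small $\tau$ we have $N\le\sqrt L$ and $I\subset[\tau/2,3\tau/4]$.

Run (10) on $I$ from $X_{t_0}=\Pi_Lw_{t_0}$, with the same noise as $w$. On $\Omega_\tau$ we have $\|X_{t_0}\|\le L$ by (6), and $\|Z(t)-Z(t_0)\|\le1$ on $I$. Apply Proposition 3.3 conditionally on the past up to time $t_0$. This gives an event $\Omega'\subset\Omega_\tau$, of the stated probability, on which the conclusion of that proposition holds on $I$. We work on $\Omega'$.

Let $\|\psi\|=1$ and $\phi_t=J^*_{t,\tau}\psi$. Let $p$ solve the second equation of (10) on $I$ with $p_{t_0}=\Pi_L\phi_{t_0}$. This initial value depends on the future noise. That is permitted, because Proposition 3.3 holds for all initial values in $S$ simultaneously.

**Comparison with the Galerkin system.** Call a quantity *negligible* if it is $O(\exp(-c\tau^{-3/2}))$, uniformly in $t\in I$ and $\psi$. Multiplication by a fixed power of $L$ preserves this property. Since $L\sqrt\tau\ge\tau^{-3/2}$, Lemma 2.3 shows that $\|\Pi_L^\perp w_t\|$ and $\|\Pi_L^\perp\phi_t\|_{5/4}$ are negligible.

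The difference $d=\Pi_Lw-X$ vanishes at $t_0$ and satisfies
$$\dot d=\nu\Delta d+B_L(w+X,\ d+\Pi_L^\perp w).$$
By (6) and (16), $\|\dot d\|\le CL^3(\|d\|+\|\Pi_L^\perp w\|)$. Since $|I|=L^{-6}$, Gronwall's inequality shows that $\|w-X\|$ is negligible.

For $\xi\in H_L$, the adjoint equation gives
$$\begin{aligned}-\frac d{dt}\langle\phi,\xi\rangle&=\langle\phi,\nu\Delta\xi+2B(w,\xi)\rangle\\&=\langle\Pi_L\phi,A(X)\xi\rangle+2\langle\phi,B_L(w-X,\xi)\rangle+2\langle\Pi_L^\perp\phi,B(w,\xi)\rangle .\end{aligned}$$
By Lemma 2.2, the last two terms are negligible, uniformly for $\|\xi\|\le1$. A second use of Gronwall's inequality shows that $\|\phi-p\|$ is negligible on $I$.

**Case 1: $\|\Pi_N\phi_{t_0}\|\ge2C_0/L$.** Then $p_{t_0}/C_0\in S$ by (7), so
$$\|\mathcal A^*\psi\|\ge\|G^*\phi\|_{L^2(I)}\ge C_0L^{-K'N}-O\big(e^{-c\tau^{-3/2}}\big).$$
We have $N\log L=O(\tau^{-1/2}|\log\tau|^3)=o(\tau^{-\gamma})$. The right side is therefore at least $C_0e^{-\tau^{-\gamma}}$ for small $\tau$. Since $\|J_{0,\tau}\|\le C_0$, inequality (17) follows.

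**Case 2: $\|\Pi_N\phi_{t_0}\|<2C_0/L$.** By (6), $\|\Pi_N^\perp J_{0,t_0}\|\le C_0e^{-N\sqrt{\tau/2}}$. Hence, for small $\tau$,
$$\|J^*_{0,\tau}\psi\|=\|J^*_{0,t_0}\phi_{t_0}\|\le2C_0^2/L+C_0^2e^{-N\sqrt{\tau/2}}\le\tau.\qquad∎$$

## 5. Proof of Theorem 1

Let $\mathcal C$ be the class of smooth functions $\varphi$ with $[D^j\varphi]_\delta<\infty$ for all $j\ge0$ and $\delta>0$. By the chain rule and Lemma 2.1, $P_{s,t}$ preserves $\mathcal C$. Moreover, for fixed $\varphi\in\mathcal C$, each norm $[D^jP_{s,t}\varphi]_\delta$ is bounded uniformly over $0\le t-s\le1$.

**Lemma 5.1.** *Fix $k\ge1$, $0<\eta<\eta'\le\eta_0$ and $\gamma\in(\frac12,\frac23)$. For all small $\tau$, all $\|w\|\le\tau^{-1/3}$ and all $\varphi\in\mathcal C$,*
$$\|D^kP_{s,s+\tau}\varphi(w)\|\le C\tau\,e^{\eta'\|w\|^2}[D^k\varphi]_{\eta'}+C\exp\Big(5\tau^{-\gamma}+\tfrac{\eta+\eta'}2\|w\|^2\Big)\sum_{j<k}[D^j\varphi]_\eta . \tag{18}$$

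*Proof.* Take $s=0$, write $J=J_{0,\tau}$, and fix unit vectors $\xi_1,\dots,\xi_k$. By (4), (5) and Cauchy–Schwarz, for every fixed $a>0$,
$$\mathbb E\big[\Gamma^a\|D^j\varphi(w_\tau)\|\big]\le Ce^{(\eta+\eta')\|w\|^2/2}[D^j\varphi]_\eta . \tag{19}$$
Expand $D^kP_{0,\tau}\varphi(w)[\xi_1,\dots,\xi_k]$ by the chain rule. Estimate (19) bounds every term except
$$\mathbb E\,D^k\varphi(w_\tau)[J\xi_1,\dots,J\xi_k].$$

To treat this term, put
$$\beta=\tau^2e^{-2\tau^{-\gamma}},\qquad\mathcal R=(\mathcal A\mathcal A^*+\beta)^{-1},\qquad v=\mathcal A^*\mathcal RJ\xi_1 .$$
Then $J\xi_1=\beta\mathcal RJ\xi_1+\mathcal Av$. We estimate the two contributions separately.

*The contribution of $\beta\mathcal RJ\xi_1$.* The spectral theorem gives $\|\beta\mathcal R\|\le1$ and $\|\beta\mathcal A^*\mathcal R\|\le\sqrt\beta$. On $\Omega'$ we have $\|J\|\le C_0$, and (17) yields
$$\|\beta\mathcal RJ\|=\|J^*\beta\mathcal R\|\le\tau+e^{\tau^{-\gamma}}\sqrt\beta=2\tau.$$
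By (4), the contribution from $\Omega'$ is bounded by the first term of (18). The contribution from its complement is at most
$$[D^k\varphi]_{\eta'}\big(\mathbb Ee^{2\eta'\|w_\tau\|^2}\big)^{1/2}\big(\mathbb E\Gamma^{4k}\big)^{1/4}\big(1-\mathbb P(\Omega')\big)^{1/4}\le C[D^k\varphi]_{\eta'}\,e^{\eta'\|w\|^2}e^{\tau^{-2/3}-c/\tau}.$$
This is also bounded by the first term of (18).

*The contribution of $\mathcal Av$.* By (5) and the identity $\mathcal D\mathcal R=-\mathcal R\,\mathcal D(\mathcal A\mathcal A^*)\,\mathcal R$,
$$\|v\|\le C\beta^{-1}\Gamma^2,\qquad\|\mathcal D_r^uv\|\le C\beta^{-2}\Gamma^4\|Gu\|.$$
Since $G$ is Hilbert–Schmidt, $v$ belongs to the Malliavin–Sobolev space $\mathbb D^{1,2}$. Its Skorokhod integral $\delta(v)$ satisfies [Nu, §1.3]
$$\mathbb E\,\delta(v)^2\le\mathbb E\|v\|^2+\mathbb E\|\mathcal Dv\|_{HS}^2\le C\beta^{-4}\,\mathbb E\Gamma^8.$$

Let $Y=D^{k-1}\varphi(w_\tau)[J\xi_2,\dots,J\xi_k]$. The chain rule and (5) give
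$$\big|\langle\mathcal DY,v\rangle-D^k\varphi(w_\tau)[\mathcal Av,J\xi_2,\dots,J\xi_k]\big|\le C\Gamma^{k-1}\|v\|\,\|D^{k-1}\varphi(w_\tau)\|.$$
Integration by parts gives $\mathbb E\langle\mathcal DY,v\rangle=\mathbb E[Y\delta(v)]$. Apply Hölder's inequality, (4) and (5), using $\eta<\eta_0$ to leave room for the powers of $\Gamma$. The contribution of $\mathcal Av$ is then at most
$$C\beta^{-2}e^{(\eta+\eta')\|w\|^2/2}[D^{k-1}\varphi]_\eta .$$
Finally, $\beta^{-2}\le Ce^{5\tau^{-\gamma}}$. ∎

**Proof of (2) for $\varphi\in\mathcal C$.** Normalise $[\varphi]_\eta=1$. We argue by induction on $k$, for all pairs $\eta<\eta'$ at once. The case $k=0$ follows from (4).

Given $\varepsilon$, choose $\gamma\in(\frac12,\frac23)$ close to $\frac12$ and $b>1$ close to $1$, so that
$$b\gamma<1,\qquad\frac{\gamma}{1-b\gamma}\le1+\varepsilon.$$
Fix $\eta''\in(\eta,\eta')$, a terminal time $T$, and $t\in(0,1]$. Put $\varphi_s=P_{s,T}\varphi$ and
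$$M(r)=\sup_{r\le T-s\le1}[D^k\varphi_s]_{\eta'},\qquad E=\sup_{t/2\le T-s\le1}\ \sum_{j<k}[D^j\varphi_s]_{\eta''}.$$
The function $M$ is bounded because $\varphi\in\mathcal C$. The induction hypothesis gives $E\le\exp(Ct^{-1-\varepsilon})$.

Choose $\tau_0$ so that Lemma 5.1 applies to the pair $(\eta'',\eta')$ for all $\tau\le\tau_0$, with $C\tau_0\le e^{-1}$. Let $r\ge t/2$, $0<\theta\le\tau_0$ and $r+\theta\le T-s\le1$. Given any $w\in H$, apply the lemma at $w$ to the identity $\varphi_s=P_{s,s+\tau}\varphi_{s+\tau}$, with
$$\tau=\min(\theta,\|w\|^{-3}).$$
Since $3\gamma<2$,
$$5\tau^{-\gamma}\le5\theta^{-\gamma}+5\|w\|^{3\gamma}\le5\theta^{-\gamma}+\tfrac{\eta'-\eta''}2\|w\|^2+C.$$
Taking suprema over $w$ and $s$ gives
$$M(r+\theta)\le e^{-1}M(r)+CE\,e^{5\theta^{-\gamma}}. \tag{20}$$

Let $\theta_j=c_1t\,j^{-b}$ for $j\ge1$, where $c_1\le\tau_0$ is so small that $c_1\sum_jj^{-b}\le\frac12$. Apply (20) along the decreasing sequence $t,\ t-\theta_1,\ t-\theta_1-\theta_2,\dots$, which stays above $t/2$. Since $M$ is bounded, the remainder tends to zero, and
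$$M(t)\le CE\sum_{j\ge1}\exp\big(-j+5(c_1t)^{-\gamma}j^{b\gamma}\big).$$
By Young's inequality, $5(c_1t)^{-\gamma}j^{b\gamma}\le j/2+Ct^{-\gamma/(1-b\gamma)}$. Hence $M(t)\le\exp(Ct^{-1-\varepsilon})$, which completes the induction.

**Extension to Borel functions.** Consider the set of Borel functions $\varphi$ with $[\varphi]_\eta\le1$ for which $P_{s,s+t}\varphi$ is smooth and satisfies $[D^kP_{s,s+t}\varphi]_{\eta'}\le\exp(Ct^{-1-\varepsilon})$ for all $k$, with the constants just obtained.

This set is closed under pointwise limits of sequences. Indeed, $P_{s,s+t}\varphi_n$ converges pointwise by dominated convergence. All its derivatives are bounded on balls, uniformly in $n$. Approximation by finite differences shows that each directional derivative converges. Taylor's formula then passes to the limit with the same bounds.

The set contains every smooth, compactly supported function of finitely many Fourier coefficients with $[\varphi]_\eta\le1$. Taking pointwise limits, it contains every continuous function with $[\varphi]_\eta\le1$, and hence every such Borel function.

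This proves (2). For $t>1$, smoothness follows from $P_{s,s+t}=P_{s,s+1}P_{s+1,s+t}$ and (4). ∎

## 6. Proof of Theorem 2

We need the approximate controllability discovered by Agrachev and Sarychev [AS]. To cover our forces we include a proof, using the scaling method of [GHM].

**Lemma 6.1.** *Let $G$ be as in (H1) and (H2). For any $s<t$, any force $f\in C([s,t];H)$ and any $w\in H$, the measure $P_{s,t}(w,\cdot)$ has full support.*

*Proof.* The solution depends continuously on the noise path, and the support of the law of $Z$ contains its Cameron–Martin space. So it suffices to prove approximate controllability when $dW$ is replaced by $h\,dt$, with $h\in L^2(s,t;U)$.

Let $\mathcal E$ be the set of $\zeta\in H$ with the following property: for every $\lambda\in\mathbb R$, any state $w$ at any time in $[s,t)$ can be steered arbitrarily close to $w+\lambda\zeta$ in arbitrarily short time. Concatenation shows that $\mathcal E$ is a closed linear subspace.

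Let $u,\zeta$ be trigonometric polynomials and let $g\in\operatorname{span}\{g_i\}$. Put
$$\bar w(r)=u+\epsilon^{-1/2}\zeta+\frac r\epsilon\big(B(\zeta,\zeta)+g\big),\qquad0\le r\le\epsilon.$$
This function solves the equation with control force $g/\epsilon$, up to an error $O(\epsilon^{-1/2})$ in $H$. Also $\|\nabla\bar w\|_\infty=O(\epsilon^{-1/2})$. By the energy estimate, the true solution starting from $w+\epsilon^{-1/2}\zeta$ differs from $\bar w$ after time $\epsilon$ by at most
$$e^{C\sqrt\epsilon}\big(\|w-u\|+C\sqrt\epsilon\big),$$
where $C$ depends on $u,\zeta,g$ but not on $w$ or the starting time.

We choose $u$ close to $w$ and then $\epsilon$ small. With $\zeta=0$, this shows that $g_i\in\mathcal E$. With $g=0$ and $\zeta\in\mathcal E$, we can add $\epsilon^{-1/2}\zeta$, evolve for time $\epsilon$, and subtract $\epsilon^{-1/2}\zeta$. The net effect is an approximate translation by $B(\zeta,\zeta)$.

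If $\zeta_1,\zeta_2\in\mathcal E$ are real Fourier modes, take $\zeta=\zeta_1+\lambda\zeta_2$. Then $B(\zeta,\zeta)=2\lambda B(\zeta_1,\zeta_2)$, so $B(\zeta_1,\zeta_2)\in\mathcal E$. Formula (3) and Lemma 3.1 now give $\mathcal E=H$.

It remains to arrive near a target exactly at time $t$. Uncontrolled solutions starting sufficiently near the target remain near it for some time $\theta\in(0,t-s)$, uniformly in the starting time. So we wait until time $t-\theta$, steer quickly to the target, and wait again. ∎

**Overlap on balls.** Fix a ball in $H$, and take $\tau$ so small that Lemma 2.3 applies to it. With probability at least $1/2$, a solution starting in that ball lies after time $\tau$ in the compact set
$$\mathcal B_\tau=\{w:\|e^{\sqrt\tau\Lambda}w\|\le C_0\tau^{-1/3}\}.$$
By Theorem 1, there is an open ball $O$ about $0$ such that $d_{TV}(P_{r,r+1}(u,\cdot),P_{r,r+1}(u',\cdot))\le\frac12$ for all $u,u'\in O$ and all $r$.

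By (H2), the translates of $f$ have compact closure $\mathcal F$ in $C([0,1];H)$. The probability of lying in $O$ at time $1$ is a lower semicontinuous function of the initial state and the force. By Lemma 6.1, it has a positive minimum on $\mathcal B_\tau\times\mathcal F$.

Combining these three facts, there is $\alpha\in(0,1)$, depending on the ball, such that
$$d_{TV}\big(P_{s,s+T}(w,\cdot),P_{s,s+T}(w',\cdot)\big)\le1-\alpha \tag{21}$$
for all $w,w'$ in the ball, all $s$, and all $T\ge3$.

**Contraction.** We follow the proof of Harris' theorem in [HM11b]. Let $V(w)=e^{\eta\|w\|^2}$. By (4), there are $T\ge3$ and $K\ge1$ with $P_{s,s+T}V\le V/4+K$ for all $s$. Take $\alpha$ in (21) for the ball $\{V\le8K\}$, and put $\beta=\alpha/(4K)$. For $w\ne w'$, write $v=V(w)+V(w')$ and define $d(w,w')=1+\beta v$. Set $d(w,w)=0$.

Under a maximal coupling of $P_{s,s+T}(w,\cdot)$ and $P_{s,s+T}(w',\cdot)$, the mean of $d$ is at most
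$$1-\alpha\mathbf 1_{\{v\le8K\}}+\beta(v/4+2K).$$
If $v\le8K$, this is at most $(1-\alpha/2)\,d(w,w')$. If $v>8K$, it is at most $1+\beta v/2\le\frac{1+\alpha}{1+2\alpha}\,d(w,w')$.

So $P_{s,s+T}$ contracts the $d$-Lipschitz seminorm, uniformly in $s$. Iterating, and using (4) on the remaining time interval, we obtain
$$|P_{s,t}\varphi(w)-P_{s,t}\varphi(w')|\le Ce^{-c(t-s)}\big(V(w)+V(w')\big)\qquad\text{whenever }|\varphi|\le V.$$
Integrate in $w'$ against $P_{s',s}(0,\cdot)$, for $s'\le s$. By (4),
$$|P_{s,t}\varphi(w)-P_{s',t}\varphi(0)|\le Ce^{-c(t-s)}V(w).$$
Thus $P_{s',t}(0,\cdot)$ converges in $V$-weighted total variation as $s'\to-\infty$. Its limit $\mu_t$ satisfies $\mu_sP_{s,t}=\mu_t$, the bound $\sup_t\mu_t(V)<\infty$, and assertion (b).

By this moment bound and Lemma 2.3, $\inf_t\mu_t(\mathcal B_\tau)\to1$ as $\tau\to0$. So the family is tight. If $(\mu_t')$ is another tight invariant family and $\varphi$ is bounded, then (b) gives $\mu'_t(\varphi)=\mu_s'(P_{s,t}\varphi)\to\mu_t(\varphi)$ as $s\to-\infty$. This proves uniqueness.

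**Equivalence.** This is Khasminskii's classical argument. Suppose $P_{s,t}(w,A)=0$, and let $r\in(s,t)$. The function $P_{r,t}\mathbf 1_A$ is continuous and nonnegative. Its integral against the fully supported measure $P_{s,r}(w,\cdot)$ is zero, so it vanishes identically. Hence $\mu_t(A)=0$, and $P_{s,t}(w',A)=0$ for every $w'$.

Conversely, if $\mu_t(A)=0$, then $P_{s,t}(w,A)=0$ for some $w$, and therefore for every $w$. This proves (a). ∎

## 7. Proof of Theorem 3

**(a)** The difference $d$ of two solutions $w,w'$ with the same noise satisfies
$$\|\dot d-\nu\Delta d\|\le C\|w+w'\|_1\|d\|_1,$$
and $\|w+w'\|_1$ is square integrable in time. Under this condition, the backward uniqueness theorem of [BT] says that $d_t=0$ implies $d_0=0$. So the solution map is almost surely injective.

If $\mathcal Z$ does not generate $\mathbb Z^2$, some nonzero translation of $\mathbb T^2$ fixes every forced mode. Let $H'$ be the subspace fixed by this translation. The flow commutes with the translation, so injectivity shows that $w_t\in H'$ if and only if $w_0\in H'$.

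If all elements of $\mathcal Z$ have the same length, let $H'$ be the range of $G$. By (3), the flow on $H'$ is affine and maps $H'$ onto itself. Injectivity gives the same equivalence.

In both cases $H'$ is a proper closed subspace, and $P_{0,t}\mathbf 1_{H'}=\mathbf 1_{H'}$ is discontinuous.

**(b)** Let $n=\lfloor1/(2\nu t)\rfloor$ and $k=(n,0)$. Let $w$ and $w'$ be driven by the same noise, starting from $0$ and from $2e^{-2n}\cos(nx_1)$ respectively.

With probability tending to $1$ as $t\to0$, we have $\sup_{r\le t}\|Z(r)\|\le t^{1/3}$. Work on this event. Since $Z$ has finitely many modes, Picard iteration as in Lemma 2.3, now with fixed weights, gives
$$\|e^{3\Lambda}w_r\|+\|e^{\Lambda}w'_r\|\le Ct^{1/3},\qquad r\le t.$$

The difference $d=w'-w$ solves $\dot d=\nu\Delta d+B(w+w',d)$. The symbol $m_r(j)=\nu r\min(|j|,n)^2$ is bounded and $1$-Lipschitz for $r\le t$. The function $\tilde d_r=e^{m_r}d_r$ satisfies
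$$\tilde d_r=d_0+\int_0^re^{-\nu(r-r')(\Lambda^2-n^2)_+}\,e^{m_{r'}}B(w_{r'}+w'_{r'},d_{r'})\,dr'.$$
We have $\|\Lambda^{5/4}e^{-\nu s(\Lambda^2-n^2)_+}\|\le C(n^{5/4}+s^{-5/8})$. Lemma 2.2 therefore yields
$$\sup_{r\le t}\|\tilde d_r-d_0\|\le Ct^{1/3}\big(tn^{5/4}+t^{3/8}\big)\sup_{r\le t}\|\tilde d_r\|\le Ct^{1/12}\sup_{r\le t}\|\tilde d_r\|.$$
For small $t$ it follows that
$$|\hat d_t(k)|\ge\tfrac12e^{-2n-\nu tn^2}\ge\tfrac12e^{-5n/2},\qquad|\hat w_t(k)|\le e^{-3n}.$$

Let $A=\{u:|\hat u(k)|\le e^{-3n}\}$. With probability tending to $1$, we have $w_t\in A$ and $w'_t\notin A$. The two initial states are at distance $\sqrt2\,e^{-2n}$, which proves (b). ∎
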